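\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\spec}{spec}
\begin{document}
\title{Localization for the Griniasty--Fishman potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrete Schr\"odinger operators with the pseudo-random potential
$2\lambda\cos(a|n|^\rho+\theta)$, where $\rho>1$ is not an integer, on the
line or on the half line with a prescribed boundary condition. For
$\lambda>1$ and almost every $(a,\theta)$, we prove that the spectrum is pure
point and that the eigenfunctions decay at least at the rate $\log\lambda$.
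Localization also holds at large coupling for every nonconstant analytic
sampling function. Finally, for every $\lambda>0$ and almost every
$(a,\theta)$, we show that eigenvalues with stretched exponentially decaying
eigenfunctions are dense in the essential spectrum.
\end{abstract}
\maketitle

\section{Introduction}
Our subject is the difference equation
\begin{equation}\label{H}
(H\psi)_n:=\psi_{n+1}+\psi_{n-1}+V_n\psi_n=E\psi_n,\qquad
V_n=f(a|n|^\rho+\theta)+W_n,
\end{equation}
where $\rho>1$ is not an integer, $f$ is real analytic on $\T=\R/2\pi\Z$, and
$(a,\theta)\in\R\times\T$. The operator $H$ acts on $\ell^2(\Z)$.

The sequence $W$ is fixed, real and finitely supported, and the main case is
$W=0$. We include it to accommodate boundary conditions. If
$W=w(\delta_1+\delta_{-1})$, the restriction of $H$ to odd sequences is the
half line operator with boundary condition $\psi_0=w\psi_1$. All of our
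theorems hold for this operator as well, for each fixed $w\in\R$.

The basic example is
\begin{equation}\label{cos}
f(x)=2\lambda\cos x,\qquad\lambda>0.
\end{equation}
Griniasty and Fishman \cite{GF} proposed it as a deterministic model of
disorder. Their work, together with that of Thouless \cite{Th} on $1<\rho<2$,
predicts that the states are localized, as they are for a random potential.
We say that $H$ is \emph{localized with rate} $\gamma>0$ if it has pure point
spectrum and every eigenfunction obeys
\begin{equation}\label{rate}
\limsup_{|n|\to\infty}\frac{\log|\psi_n|}{|n|}\le-\gamma .
\end{equation}

Our first theorem confirms the prediction above Herman's threshold
$\lambda=1$.

\begin{thm}\label{thmcos}
Let $f$ be given by \eqref{cos} with $\lambda>1$. For almost every
$(a,\theta)$, the operator $H$ is localized with rate $\log\lambda$.
\end{thm}

For other sampling functions we have the following.

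\begin{thm}\label{thmanalytic}
Let $f=\lambda v$, with $v$ real analytic and nonconstant. There is
$\lambda_0=\lambda_0(v,W)$, independent of $\rho$, such that for
$\lambda>\lambda_0$ and almost every $(a,\theta)$, the operator $H$ is
localized with rate $\frac12\log\lambda$.
\end{thm}

Our last theorem places no restriction on the coupling.

\begin{thm}\label{thmdense}
Let $f$ be given by \eqref{cos} with any $\lambda>0$. There is
$\nu=\nu(\rho)>0$ such that, for almost every $(a,\theta)$, the eigenvalues
of $H$ whose eigenfunctions are $O(e^{-|n|^\nu})$ are dense in
$\spec_{ess}(H)=[-2-2\lambda,2+2\lambda]$.
\end{thm}

Theorem \ref{thmdense} would be false for $\rho=1$, since the almost Mathieu
operator has no eigenvalues when $\lambda<1$. It falls short of the full
prediction: for $\lambda\le1$ we neither exclude an additional singular
continuous component nor prove exponential decay.

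Earlier rigorous work on \eqref{H} concerns the spectrum as a set and the
Lyapunov exponent. Bourgain \cite{Bo} obtained positive exponents on a large
set of energies at small coupling. Kr\"uger identified the essential spectrum
\cite{Kr1} and related the exponent to those of skew-shift models \cite{Kr2}.
Through spectral averaging \cite{SiW}, information at Lebesgue almost every
energy can give point spectrum for almost every boundary condition. It does
not decide the matter for a prescribed one, and indeed a generic boundary
condition has no eigenvalues in the essential spectrum \cite{Go,DMS}. We know
of no earlier proof of localization for \eqref{H}, at any coupling, on the
line or with a prescribed boundary condition.

More is known for polynomial phases, which are generated by a dynamical
system. Localization was proved in \cite{Ji,BG} for linear phases, and in
\cite{BGS} for quadratic phases at large coupling. Shi and Wen \cite{ShW}
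recently obtained pure point spectrum for $\tan\pi(\theta+n^2\alpha)$ at all
couplings and almost all $(\theta,\alpha)$; see also \cite{AC} for quadratic
skew-shifts. From this theory we borrow the lower bounds of Herman \cite{He}
and Sorets--Spencer \cite{SS}, and the use of subharmonic functions,
semialgebraic sets and the avalanche principle \cite{BG,GS1,BGS}. The
imaginary part of the phase serves as a parameter, as in \cite{SS,Av}.

The proofs turn on whether a finite volume eigenvalue moves with $\theta$. If
it does, we can vary $a$ and $\theta$ together so that the potential in a
distant interval is almost frozen, and this removes resonances with that
interval. Under the hypotheses of Theorems \ref{thmcos} and
\ref{thmanalytic}, a large deviation estimate shows that all relevant
eigenvalues move. We derive that estimate from a recursion which lowers the
imaginary part of the phase in steps whose sum behaves like a harmonic series.

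Sections \ref{sprelim}--\ref{sproofs} contain the proofs of Theorems
\ref{thmcos} and \ref{thmanalytic}. In Section \ref{sdense} we construct
moving eigenvalues near the band edges of periodic operators, and use them to
prove Theorem \ref{thmdense}.

\section{Preliminary Lemmas}\label{sprelim}
For an interval $J=[p,q]\subset\Z$, let $H_J$ be the restriction of $H$ to
$J$, and put $P_J=\det(E-H_J)$ and $G_J=(H_J-E)^{-1}$. The transfer matrix is
\begin{equation}\label{M}
M_J=\prod_{n=q}^{p}\begin{pmatrix}E-V_n&-1\\1&0\end{pmatrix}
=\begin{pmatrix}P_{[p,q]}&-P_{[p+1,q]}\\
P_{[p,q-1]}&-P_{[p+1,q-1]}\end{pmatrix}.
\end{equation}
We allow the phase to be complex, write $u_J=\log\|M_J\|$, and set
\[
\Lambda_J(t)=\int_\T u_J(\theta+it)\frac{d\theta}{2\pi},\qquad
S_J(t)=\max_{\theta\in\T}u_J(\theta+it).
\]
These quantities also depend on the real parameters $a$ and $E$.

In this section and the next, we fix a compact interval $\cE\subset\R$ and
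numbers $0<T<T_1$ and $\gamma>0$, and assume the following.
\begin{enumerate}[(i)]
\item $f$ is bounded and holomorphic on the strip $|\mathrm{Im}\,z|<T_1$.
\item $|f(\theta+iT)+W_n-E|\ge3$ for all $\theta\in\T$, $n\in\Z$ and
$E\in\cE$.
\item $\Lambda_J(0)\ge\gamma|J|$ for all intervals $J$, all $a\in\R$ and all
$E\in\cE$.
\end{enumerate}
We restrict $a$ to an arbitrary interval of length one. Positive constants
$c,C$ may depend on $f,W,\rho$ and the data above. A \emph{dyadic} number is
a power of $2$.

The function $u_J$ is subharmonic, satisfies $0\le u_J\le C|J|$, and is
invariant under conjugation. Hence $\Lambda_J$ and $S_J$ are even and convex,
and for $t,t'$ in a fixed neighborhood of $[0,T]$,
\begin{equation}\label{basic}
\Lambda_J(t)\ge\gamma|J|,\qquad |S_J(t)-S_J(t')|\le C_0|J||t-t'|.
\end{equation}

We use two standard tools. The first is the avalanche principle
\cite{GS1,GS2}. Suppose that $B_1,\dots,B_Q\in SL_2(\mathbb C)$ satisfy
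$\|B_j\|\ge\mu>Q$ and $\|B_{j+1}\|\|B_j\|<\mu^{1/2}\|B_{j+1}B_j\|$, with $\mu$
large. Then
\begin{equation}\label{AP}
\Big|\log\|B_Q\cdots B_1\|+\sum_{j=2}^{Q-1}\log\|B_j\|
-\sum_{j=1}^{Q-1}\log\|B_{j+1}B_j\|\Big|\le\frac{CQ}{\mu}.
\end{equation}
The second concerns $s\ge2$ real polynomials of degree at most $d\ge2$ in a
fixed number of variables \cite[Chapters 7 and 14]{BPR}. They have at most
$(sd)^C$ sign patterns. A set defined by their signs has at most $(sd)^C$
components, and each coordinate projection of it is defined by at most
$(sd)^C$ polynomials of degree at most $(sd)^C$.

\begin{lemma}\label{top}
If $J$ is the union of adjacent intervals $J'$ and $J''$, then
$u_{J'}+u_{J''}-u_J\le2$ on the line $\mathrm{Im}\,z=T$.
\end{lemma}
\begin{proof}
By (ii) and induction in the three term recurrence,
\begin{equation}\label{ratio}
|P_{[p,q]}/P_{[p,q-1]}|\ge|E-V_q|-\tfrac12\ge2,
\end{equation}
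and likewise at the left endpoint. Thus $|P_I|\le\|M_I\|\le2|P_I|$ for every
interval $I$. Multiplying the matrices \eqref{M} gives
$|P_J|\ge\frac34|P_{J'}P_{J''}|$, and $\log\frac{16}3<2$.
\end{proof}

\begin{lemma}\label{cartan}
Let $t\in[0,T]$, let $\delta>0$ be small, and suppose that
$S_J(t)-\Lambda_J(t)\le\delta^2|J|$. Then for $|t'-t|\le\delta$ and $\eta>0$,
\[
\mes\{\theta:|u_J(\theta+it')-\Lambda_J(t)|>\eta|J|\}\le Ce^{-c\eta/\delta}.
\]
\end{lemma}
\begin{proof}
By \eqref{basic}, $u_J(\theta+it')\le\Lambda_J(t)+C\delta|J|$, so only
downward deviations matter. The function
\[
g(z)=10C_0+\frac{S_J(t)-u_J(z)}{\delta|J|}
\]
is nonnegative and superharmonic for $|\mathrm{Im}\,z-t|<10\delta$. By
hypothesis, every arc of length $\delta$ on the line $\mathrm{Im}\,z=t$
contains a point $z_0$ with $g(z_0)\le10C_0+2\pi$. The Riesz decomposition
and Harnack's inequality give
\[
g(z_0+\delta\zeta)\le C+\int_{|\xi|\le3}\log\frac{10}{|\zeta-\xi|}\,d\mu(\xi),
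\qquad|\zeta|\le2,
\]
with a positive measure $\mu$ of mass at most $C$. By Jensen's inequality,
$e^{cg}$ has bounded mean on the corresponding arc at height $t'$. We sum over
arcs and apply Markov's inequality.
\end{proof}

The next lemma takes the place of an ergodic theorem. It is important that
its exceptional set depends on neither $\theta$ nor $E$.

\begin{lemma}\label{equi}
There is an integer $A\ge2$ with the following property. Let $m$ be large,
let $t\in[0,T]$, and let $K$ be an interval with $|K|\ge m^A$, partitioned
into intervals $b$ of length $m$. For all $a$ outside a set of measure $1/m$,
\begin{equation}\label{equieq}
\sup_{\theta\in\T,\,E\in\cE}
\Big|\sum_b\big(u_b(\theta+it)-\Lambda_b(t)\big)\Big|\le\frac{C|K|}m .
\end{equation}
\end{lemma}
\begin{proof}
Put $B=|K|/m$, $X=\max_{n\in K}|n|$ and $g=\rho X^{\rho-1}$. Let $n_b$ be the
first site of $b$, and let $y_b=|n_b|^\rho$. Divide the range of $a$ into
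cells with lengths between $1/(2mg)$ and $1/(mg)$. It suffices to work in one
cell, where we write $a=a_0+\tau/(mg)$ with $0\le\tau\le1$.

\emph{Polynomial approximation.} The matrix $M_b(\theta-ay_b+it)$ involves
$f$ at the points
\[
\theta+it+a_0(|n|^\rho-y_b)+\tau\xi_n,\qquad n\in b,
\]
where $|\xi_n|\le1$. Truncate the Fourier series of $f$, and then the Taylor
series in $\tau$, at degree $O(m)$. We obtain a real polynomial
$F_b(\cos\theta,\sin\theta,\tau,E)$ of degree $O(m^2)$ which differs by at
most $1$ from the squared Hilbert--Schmidt norm of this matrix. That squared
norm is at least $2$, so $U_b=\frac12\log F_b$ satisfies
\[
0\le U_b\le Cm,\qquad|u_b(\theta+it)-U_b(\theta+ay_b)|\le1.
\]
As a function of $\theta$, $U_b$ has $O(m^2)$ intervals of monotonicity, and
so has variation $O(m^3)$. Let $U_b^+(\theta)$ and $U_b^-(\theta)$ be its
maximum and minimum on $[\theta-m^{-3},\theta+m^{-3}]$. Then
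$\int(U_b^+-U_b^-)\,d\theta\le C$, and both functions have mean
$\Lambda_b(t)+O(1)$.

\emph{A small net.} Regard $U^\pm$ as a function of $(b,\theta)$, with the
uniform probability measure, depending on the parameters $(\tau,E)$. We claim
that each of these two families has an $m^{-3}$-net in $L^1$ with at most
$m^{C_1}$ elements, where $C_1$ is independent of $B$. We follow Dudley's
sampling argument \cite{Du}.

Take $\mathcal N\ge2$ members at mutual distances at least $m^{-3}$. For a
uniformly random triple $(b,\theta,s)$ with $s\in[0,Cm]$, the test
$U^\pm_b(\theta)>s$ distinguishes two given members with probability at least
$cm^{-4}$. Hence some $O(m^4\log\mathcal N)$ tests distinguish all pairs. By
the projection bound, each test is decided by the signs of $m^C$ polynomials
in $(\tau,E)$ of degree $m^C$. Counting sign patterns gives
$\mathcal N\le(m\log\mathcal N)^C$, which proves the claim.

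\emph{Oscillation in $a$.} Let $0<s<1$. The proportion of pairs $b,b'$ with
$||n_b|-|n_{b'}||<s|K|$ is at most $C(s+1/B)$. For the other pairs we have
$\max(|n_b|,|n_{b'}|)\ge sX/2$, and therefore
$|y_b-y_{b'}|\ge cs^\rho Bmg$. Choose $s=B^{-1/(\rho+1)}$. For a net element
$h=(h_b)$ and an integer $l\neq0$, expanding the square shows that
\[
Z_{h,l}(a)=\frac1B\sum_b\hat h_b(l)e^{ilay_b}
\]
has mean square at most $Cm^2B^{-1/(\rho+1)}$ on the cell.

Let $\chi$ be the triangular kernel of mean one supported on
$[-m^{-3},m^{-3}]$. Then $\hat\chi\ge0$ and
$\sum_l\hat\chi(l)=\|\chi\|_\infty\le Cm^3$. The mean on the cell of
\[
Z(a)=\sum_h\sum_{l\ne0}\hat\chi(l)|Z_{h,l}(a)|
\]
is at most $Cm^{C_1+4}B^{-1/(2\rho+2)}$, which is less than $1/m$ if $A$ is
large. Thus $Z\le1$ outside a proportion $1/m$ of the cell.

Finally, $\chi*U_b^-\le U_b\le\chi*U_b^+$. Replacing $U^\pm$ by the nearest
net element changes $B^{-1}\sum_b(\chi*U_b^\pm)(\theta+ay_b)$ by at most
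$m^{-3}\|\chi\|_\infty\le C$. The resulting Fourier series in $\theta$ has
constant term $B^{-1}\sum_b\Lambda_b(t)+O(1)$, and its other terms contribute
at most $Z(a)$.
\end{proof}

\section{A recursion relation}
For an interval $J$ of dyadic length, with halves $J'$ and $J''$, define
\[
\Delta_J(t)=\max_{E\in\cE}
\frac{\Lambda_{J'}(t)+\Lambda_{J''}(t)-\Lambda_J(t)}{|J|},\qquad
\Omega_J(t)=\max_{E\in\cE}\frac{S_J(t)-\Lambda_J(t)}{|J|}.
\]
Both are continuous functions of $a$ with values in $[0,C]$. We will estimate
\[
p(k,t)=\sup_{|J|=2^k}\mes\{a:\Delta_J(t)>k^{-10}\}.
\]
By Lemma \ref{top},
\begin{equation}\label{initial}
p(k,T)=0\quad\text{for all large }k.
\end{equation}

\begin{lemma}\label{osc}
If $k$ is large, $|J|=2^k$ and $t\in[0,T]$, then
\[
\mes\{a:\Omega_J(t)>k^{-8}\}\le
k^{10}\Big(2^{-k/A}+\max_{k/A\le j\le k}p(j,t)\Big).
\]
\end{lemma}
\begin{proof}
Bisect $J$ repeatedly, down to intervals $b$ of length
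$m=2^{\lfloor k/A\rfloor}$. Since $u_J\le\sum_bu_b$, Lemma \ref{equi} gives
$S_J(t)\le\sum_b\Lambda_b(t)+C|J|/m$ outside a set of measure $1/m$.

Let $\pi_j(a)$ be the proportion of intervals $K$ of length $2^j$ in the
bisection for which $\Delta_K(t)>j^{-10}$. Telescoping
$\sum_b\Lambda_b-\Lambda_J$, we find
\[
\Omega_J(t)\le\frac Cm+\sum_{k/A<j\le k}\big(j^{-10}+C\pi_j(a)\big)
\le Ck^{-9}+C\sum_{k/A<j\le k}\pi_j(a).
\]
As $\int\pi_j\,da\le p(j,t)$, Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{recursion}
There is $c_0>0$ such that, for large $k$ and $t,t'\in[0,T]$ with
$|t-t'|\le c_0/\log k$,
\begin{equation}\label{rec}
p(k,t')\le k^{22}\Big(2^{-k/(2A)}+\max_{k/(2A)\le j\le k}p(j,t)\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $|J|=2^k$, and let $Q$ be the dyadic number in $[k^{11},2k^{11})$. Divide
$J$ into consecutive intervals $b_1,\dots,b_Q$ of length $m=2^j$, and put
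$d_l=b_l\cup b_{l+1}$. Note that $j\ge k/2$. By Lemma \ref{osc}, outside a set
of $a$ whose measure is at most the right side of \eqref{rec}, we have
\[
\Omega_{b_l}(t)\le j^{-8},\qquad\Omega_{d_l}(t)\le j^{-8},\qquad
\Delta_{d_l}(t)\le j^{-10}\qquad\text{for all }l.
\]
Fix such an $a$, and fix $E\in\cE$.

Apply Lemma \ref{cartan} to every $b_l$ and $d_l$, with $\delta=c_0/\log k$
and $\eta=\gamma/40$. If $c_0$ is small, the exceptional phases have total
measure at most $CQe^{-c/\delta}\le k^{-11}$. For the other phases,
\eqref{basic} shows that at $\theta+it'$,
\[
u_{b_l}\ge\frac{\gamma m}2,\qquad
u_{b_l}+u_{b_{l+1}}-u_{d_l}\le\frac{\gamma m}{10}+2mj^{-10}<\frac{\gamma m}4.
\]
We may therefore use \eqref{AP} with $\mu=e^{\gamma m/2}$ on $J$ and on its
two halves. Everything cancels except the terms at the midpoint:
\[
u_{J'}+u_{J''}-u_J=u_{b_{Q/2}}+u_{b_{Q/2+1}}-u_{d_{Q/2}}+O(Q/\mu)\le Cm.
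\]
On the exceptional phases the left side is at most $C|J|$. Integration gives
$\Delta_J(t')\le C/Q+Ck^{-11}\le k^{-10}$.
\end{proof}

We can now prove the estimate needed on the real axis. Let $\Theta_R(E)$ be
the set of $\theta\in\T$ for which some unit vector $v\in\R^2$ satisfies
\[
\|M_{(0,R]}v\|\le R^2,\qquad\|M_{(-R,0]}^{-1}v\|\le R^2.
\]

\begin{lemma}\label{mainlemma}
For almost every $a$ and all sufficiently large $R=2^k$, we have
$\mes\Theta_R(E)\le e^{-k^3}$ for every $E\in\cE$.
\end{lemma}
\begin{proof}
Start from $k_0=k$ and $t_0=0$. Put $t_{l+1}=\min(T,t_l+c_0/\log k_l)$, and
choose $k_{l+1}\in[k_l/(2A),k_l]$ to maximize $p(\cdot,t_{l+1})$. We stop on
reaching $T$, which takes at most $C\log k$ steps. While $k_l$ is large,
\[
\log\log k_l-\log\log k_{l+1}\le\frac{2\log(2A)}{\log k_l}.
\]
At every step but the last, the right side is a constant multiple of
$t_{l+1}-t_l$. Thus $\log\log k_l$ drops by a bounded amount in total. By
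induction, $k_l\ge k^\epsilon$ throughout, for a constant $\epsilon>0$. Now
\eqref{rec} and \eqref{initial} give
\[
p(k,0)\le e^{C\log^2k}\,2^{-k^\epsilon/(2A)},
\]
which decays faster than any power of $k$.

Let $J=(-R,R]$, with left half $J'$ and right half $J''$. By Lemma \ref{osc}
and the Borel--Cantelli lemma, for almost every $a$ and all large $k$, the
numbers $\Delta_J(0)$, $\Omega_J(0)$, $\Omega_{J'}(0)$ and $\Omega_{J''}(0)$
are at most $k^{-8}$.

Suppose that $\theta\in\Theta_R(E)$, and let $w$ be a unit vector orthogonal
to $v$. We have $M_J=M_{J''}(vv^T+ww^T)M_{J'}$ and
$\|w^TM_{J'}\|=\|M_{J'}^{-1}v\|$. Hence, by (iii),
\[
u_J(\theta)\le\max(u_{J'}(\theta),u_{J''}(\theta))+\log(2R^2)
\le\Lambda_J(0)-\gamma R/2.
\]
Lemma \ref{cartan} with $\delta=k^{-4}$ bounds the measure of such $\theta$
by $Ce^{-ck^4}$.
\end{proof}

\section{Proofs of theorems}\label{sproofs}
The four lemmas of this section do not use (ii) or (iii), and we will need
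them again in Section \ref{sdense}. Fix $\beta,\kappa\in(0,\frac14)$. The
scales $\ell$ and $N$ will always be large and dyadic, and we write
$\sigma_\ell=\exp(-\ell^\beta)$.

\begin{defn}
A \emph{branch of scale $\ell$} is one of the ordered eigenvalues
$e(a,\theta)$ of $H_I$, for an interval $I\subset[-\ell,\ell]$, with $f$
replaced by its Fourier sum of degree $\ell$. It is \emph{mobile} at
$(a,\theta)$ if
\[
|\partial_\theta e(a,\theta')|>\sigma_\ell\quad\text{whenever }
|\theta'-\theta|\le\sigma_\ell .
\]
An energy is \emph{mobile at scale $\ell$} if it lies within
$\exp(-\ell^{3\beta})$ of a mobile branch of that scale.
\end{defn}

There are at most $(2\ell+1)^3$ branches. They are simple eigenvalues, hence
real analytic, and they satisfy $|\partial_\theta e|\le C$ and
$|\partial_ae|\le C\ell^\rho$.

\begin{lemma}\label{flat}
Fix $a$. For each branch of scale $\ell$, the set
$\{\theta:|\partial_\theta e|\le\sigma_\ell\}$ and its complement consist of
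at most $\ell^C$ arcs. There is a set $F_\ell(a)\subset\R$ of at most
$\ell^C$ points such that every branch which is not mobile at $(a,\theta)$
takes there a value within $C\sigma_\ell$ of $F_\ell(a)$.
\end{lemma}
\begin{proof}
The characteristic polynomial $P$ of the truncated matrix has degree
$O(\ell^2)$ in $(E,\cos\theta,\sin\theta)$. The set where $P=0$ and
$(\partial_\theta P)^2\le\sigma_\ell^2(\partial_EP)^2$ therefore has at most
$\ell^C$ components. Each is an arc in the graph of one branch, along which
$E$ varies by at most $2\pi\sigma_\ell$. Take one value of $E$ from each
component, for each $I$.
\end{proof}

\begin{lemma}\label{close}
Let $\psi$ be a real solution of \eqref{H}, with $E$ in a fixed bounded set.
Suppose that $|\psi_n|\le\ell^2$ for $|n|\le\ell+1$, and that
$\sum_{|n|\le\ell/2}\psi_n^2\ge1$. If each of the two intervals
$3\ell/4<\pm n\le\ell$ contains an interval $b$ with $u_b\ge\ell^{4\beta}$,
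then $E$ lies within $\exp(-\ell^{3\beta})$ of a branch of scale $\ell$.
\end{lemma}
\begin{proof}
Let $r_n$ be the length of $(\psi_{n+1},\psi_n)$, and complete the direction
of this vector to a positively oriented orthonormal basis. In these bases the
one step transfer matrices are triangular, with diagonal entries
$(r_n/r_{n-1})^{\pm1}$ and a bounded off-diagonal entry. Multiplying them gives
\[
\|M_b\|\le C|b|\,(\max r_n/\min r_n)^2,
\]
where $n$ ranges over $b$ and its left neighbor. Hence there are
$p\in[-\ell-1,-3\ell/4]$ and $q\in[3\ell/4,\ell]$ with
$r_p,r_q\le\exp(-\ell^{4\beta}/3)$. The restriction of $\psi$ to $I=[p+1,q]$
has norm at least one, and $\|(H_I-E)\psi\|\le r_p+r_q$. Truncating $f$ adds
an error $O(e^{-c\ell})$.
\end{proof}

Call an interval $I$ \emph{$N$-admissible} if $I\subset\{N\le|n|\le8N\}$ and
$|I|\le N^{1-\kappa}$.

\begin{lemma}\label{shear}
For almost every $(a,\theta)$ the following holds. If $E$ is mobile at all
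large scales, then $\|G_I(E)\|\le N^5$ for all large $N$ and all
$N$-admissible $I$.
\end{lemma}
\begin{proof}
Given $N$, choose $\ell$ with $\ell^{2\beta}\le\log N<(2\ell)^{2\beta}$. Then
$\ell$ and $1/\sigma_\ell$ are $N^{o(1)}$. Fix a branch $e$ of scale $\ell$,
an admissible $I$, a site $n_0\in I$, and an ordered eigenvalue $\tilde e$ of
$H_I$. Let $\mathcal B$ be the set of $(a,\theta)$ where $e$ is mobile and
$|e-\tilde e|\le N^{-4}$.

Consider a segment $a=a_0-\theta|n_0|^{-\rho}$, $0\le\theta\le2\pi$. Along it,
the phase at $n\in I$ has derivative $1-|n/n_0|^\rho=O(N^{-\kappa})$, so
$\tilde e$ has Lipschitz constant $O(N^{-\kappa})$. Suppose that two points of
the segment lie in $\mathcal B$, and that their $\theta$-coordinates differ by
$s\le\sigma_\ell$. Changing first $\theta$ and then $a$ in $e$, we obtain
\[
2N^{-4}\ge\big(\sigma_\ell-C\ell^\rho N^{-\rho}-CN^{-\kappa}\big)s
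\ge\sigma_\ell s/2 .
\]
Thus $\mathcal B$ meets every such segment in measure
$O(\sigma_\ell^{-2}N^{-4})$. By Fubini's theorem, the same bound holds for the
area of $\mathcal B$ when $a$ ranges over a unit interval.

There are at most $N^{3+o(1)}$ choices of $e$, $I$ and $\tilde e$. By the
Borel--Cantelli lemma, almost every $(a,\theta)$ avoids all these sets for
large $N$. Since $\exp(-\ell^{3\beta})\le N^{-4}/2$, the lemma follows.
\end{proof}

Polynomial resolvent bounds turn large transfer matrices into decay, as in
the barrier method of \cite{KMP}.

\begin{lemma}\label{decay}
Suppose that $\|G_I(E)\|\le N^5$ for all $N$-admissible $I$. If such an $I$
contains disjoint intervals $b_1,\dots,b_s$, then
\begin{equation}\label{detlower}
\log|P_I|\ge\sum_{j=1}^su_{b_j}-C(s+1)\log N.
\end{equation}
If $2N\le|n|\le4N$ and $L=\lfloor N^{1-\kappa}/3\rfloor$, every solution of
\eqref{H} satisfies
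\begin{equation}\label{poisson}
|\psi_n|\le N^5\Big(\frac{|\psi_{n-L-1}|}{|P_{[n-L,n-1]}|}
+\frac{|\psi_{n+L+1}|}{|P_{[n+1,n+L]}|}\Big).
\end{equation}
\end{lemma}
\begin{proof}
By Cramer's rule, deleting an endpoint of $I$ multiplies $|P_I|$ by at most
$N^5$. Hence $1\le\|M_I\|\le2N^{10}|P_I|$. Cutting $I$ into $I'$ and $I''$ is
a perturbation of rank two and norm one, so
$|P_{I'}P_{I''}|\le(1+N^5)^2|P_I|$. Cutting at the ends of all the $b_j$ gives
\eqref{detlower}.

For \eqref{poisson}, take $I=[p,q]=[n-L,n+L]$. Then
$\psi_n=-G_I(n,p)\psi_{p-1}-G_I(n,q)\psi_{q+1}$. Cramer's rule gives
$|G_I(n,q)|=|G_I(n,n)/P_{[n+1,q]}|$, and similarly at $p$.
\end{proof}

We recall a form of Shnol's theorem. Let $\varphi$ be a real, finitely
supported unit vector with spectral measure $\mu$. For $\mu$-almost every $E$,
the Radon--Nikodym derivatives $\psi_n=d\mu_{\delta_n,\varphi}/d\mu$ form a
real solution of \eqref{H}. Since $\int\psi_n^2\,d\mu\le1$, we have
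\begin{equation}\label{shnol}
\sum_n\varphi_n\psi_n=1,\qquad\int\sum_n\frac{\psi_n^2}{1+n^2}\,d\mu<4.
\end{equation}
The sets of $(a,\theta)$ for which there is a solution with given growth
properties are projections of Borel sets, and so are measurable. We may
therefore argue first for almost every $a$, and then for almost every
$\theta$.

\begin{prop}\label{criterion}
Assume \textup{(i)--(iii)}. For almost every $(a,\theta)$, the spectrum of $H$
in the interior of $\cE$ is pure point, and the corresponding eigenfunctions
obey \eqref{rate}.
\end{prop}
\begin{proof}
Take $\beta=1/(5A)$ and $\kappa=1/(8A)$. We apply Lemma \ref{equi}, with
$t=0$, to two families of intervals.
\begin{enumerate}[(a)]
\item For each $\ell$, the intervals $3\ell/4<\pm n\le\ell$, with $m$ the
largest dyadic number such that $m^A\le\ell/4$.
\item For each $N$, consecutive intervals of length $m^A$ covering
$[-8N,8N]$, with $m=\lfloor N^{(1-2\kappa)/A}\rfloor$. There are
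$O(N^{2\kappa})$ of them.
\end{enumerate}
The exceptional measures are summable. Fix $a$ such that \eqref{equieq} holds
for all but finitely many of these intervals, and such that the conclusion of
Lemma \ref{mainlemma} holds.

Let $R$ be the largest dyadic number with $R\le\ell^{\beta/2}$. The union of
the sets $\Theta_R(E_*)$ over $E_*\in F_\ell(a)\cap\cE$ has measure at most
$\ell^Ce^{-c\log^3\ell}$. Fix $\theta$ which lies in only finitely many of
these unions, and for which the conclusion of Lemma \ref{shear} holds.

Let $E$ be interior to $\cE$, and let $\psi$ be a real solution with
$\psi_n=O(1+|n|)$ and $\psi_0^2+\psi_1^2=1$. By \eqref{shnol}, applied to
$\delta_0$ and $\delta_1$, it suffices to prove \eqref{rate} for $\psi$.

By (iii), each large interval in (a) contains a block with
$u_b\ge\gamma m-C\ge\ell^{4\beta}$. Thus Lemma \ref{close} applies. If $E$ is
not mobile at a large scale $\ell$, Lemma \ref{flat} gives
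$E_*\in F_\ell(a)\cap\cE$ with $|E-E_*|\le C\sigma_\ell$. Replacing $E$ by
$E_*$ changes transfer matrices of length $R$ by at most
$e^{CR}\sigma_\ell\le1$. Hence $\theta\in\Theta_R(E_*)$, which we have
excluded. So $E$ is mobile at all large scales, and Lemmas \ref{shear} and
\ref{decay} apply.

Let $I$ be an admissible interval of length $L$. We use \eqref{detlower} with
the blocks of those intervals in (b) that lie in $I$, and obtain
\[
\log|P_I|\ge\gamma(L-2m^A)-C\frac Lm\log N=(\gamma-o(1))L.
\]
Fix $0<\gamma'<\gamma$. By \eqref{poisson}, there is $n_0$ such that
\[
|\psi_n|\le e^{-\gamma'(L+1)}\max_\pm|\psi_{n\pm(L+1)}|
\qquad\text{for }|n|>n_0,
\]
where $L=L(n)=o(|n|)$. Starting at $n$, iterate until we reach $[-n_0,n_0]$
or have travelled a total distance of at least $|n|$. We stay in
$[-3|n|,3|n|]$ and travel at least $|n|-n_0$, so
$\psi_n=O(|n|e^{-\gamma'|n|})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcos}]
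Let the interior of $\cE$ contain the spectra of all the operators $H$.
Condition (i) is clear, and (ii) holds for large $T$ because
$|\cos(\theta+iT)|\ge\sinh T$. Condition (iii), with $\gamma=\log\lambda$, is
Herman's argument \cite{He}: $e^{i|J|\theta}P_J$ is a polynomial in
$e^{i\theta}$ whose constant term has modulus $\lambda^{|J|}$. Now apply
Proposition \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmanalytic}]
Let $v$ be bounded and holomorphic for $|\mathrm{Im}\,z|<T_1$. For each real
$y$, the function $v-y$ has no zeros on some line $\mathrm{Im}\,z=T$ with
$0<2T<T_1$. By compactness, $[-\|v\|_\infty-1,\|v\|_\infty+1]$ is covered by
the interiors of finitely many compact intervals $Y$, each with a height $T$
such that $|v(\theta+iT)-y|\ge\epsilon>0$ for all $\theta$ and all $y\in Y$.

For large $\lambda$, the interiors of the intervals $\cE=\lambda Y$ cover the
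spectrum, and (ii) holds on each of them. By \eqref{ratio},
$\Lambda_J(T)\ge|J|\log(\epsilon\lambda/2)$, while trivially
$\Lambda_J(2T)\le|J|\log(C\lambda)$ with $C=C(v,W)$. Convexity gives the
Sorets--Spencer bound
\[
\Lambda_J(0)\ge2\Lambda_J(T)-\Lambda_J(2T)\ge\tfrac12|J|\log\lambda
\]
for $\lambda>\lambda_0(v,W)$. We apply Proposition \ref{criterion} to each
$\cE$.
\end{proof}

\section{Existence of eigenvalues at every coupling}\label{sdense}
Let $f$ be given by \eqref{cos}. Since $f$ is even, we may assume $a>0$. In
this section constants may depend on $a$ and on the periodic operators
introduced below.

For $q\ge1$ put $\omega=2\pi/q$, and let $h(x)$ be the periodic Schr\"odinger
operator with potential $2\lambda\cos(\omega n+x)$. For large positive $n$,
\[
V_n=2\lambda\cos(\omega n+g_n),\qquad g_n=an^\rho+\theta-\omega n.
\]
Thus $H$ resembles a periodic operator wherever $g_n$ varies slowly modulo
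$2\pi$. Let $r=\lfloor\rho\rfloor$ and $\nu=3^{-r-1}(r+1-\rho)$. We take
$\beta=\nu/5$ and $\kappa=(\rho-r)/5$ in Section \ref{sproofs}.

\begin{lemma}\label{stretch}
Let $N$ be large, and let $Y\subset[N,8N]$ be an interval of length at least
$N^{r+1-\rho}\log N$. Put $\epsilon=N^{-9\nu}$.
\begin{enumerate}[(a)]
\item If $E$ is at a fixed positive distance from $\spec h(y)$ for some $y$,
then $Y$ contains an interval $b$ with $u_b\ge cN^{2\nu}$. The bound is
uniform in $\theta$, $y$ and bounded $E$.
\item There are a site $n_0$ and numbers $\xi_n$, independent of $\theta$,
such that for $|n-n_0|\le1/\epsilon$ we have $n\in Y$ and
$g_n\equiv g_{n_0}+\xi_n\pmod{2\pi}$. The sequence $\xi$ has its minimum
$\xi_{n_0}=0$ at $n_0$, and its second differences lie in
$[c\epsilon,C\epsilon]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\nabla$ for the forward difference, and put $\epsilon_j=N^{-3^j\nu}$.
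On $Y_{r+1}=Y$, the sequence $\nabla^{r+1}g$ is positive and comparable to
$\epsilon_{r+1}$.

Suppose that $\nabla^{j+1}g$ is, modulo $2\pi$, positive and comparable to
$\epsilon_{j+1}$ on an interval $Y_{j+1}$ with
$\epsilon_{j+1}|Y_{j+1}|\to\infty$. Then $\nabla^jg$ winds many times around
$\T$ in steps of that size. For any $y_j$, it therefore stays in
$[y_j+\epsilon_j,y_j+2\epsilon_j]$ on a subinterval $Y_j$ of length comparable
to $\epsilon_j/\epsilon_{j+1}=\epsilon_j^{-2}$. We iterate with $y_j=0$ for
$j\ge1$, and $y_0=y$.

On $b=Y_0$ the potential is within $CN^{-\nu}$ of that of $h(y)$. The transfer
matrices over successive periods are then small perturbations of a single
hyperbolic matrix, so they preserve and expand a common cone. This proves (a).

For (b), note that $\epsilon=\epsilon_2$. Choose $n_0$ in the middle third of
$Y_2$ where $\nabla g$ passes through $0$ modulo $2\pi$, and sum the second
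differences from there.
\end{proof}

Near the turning point $n_0$, a band of the periodic operator traps a state.
We show that its energy moves with $\theta$.

\begin{lemma}\label{well}
Let $U\subset(-2-2\lambda,2+2\lambda)$ be an open interval, let $q$ be large
depending on $U$, and let $\eta>0$. For all large $N$ there are arcs, bounded
in number independently of $N$, which cover $\T$ up to measure $\eta$. On each
arc there is a smooth function $e_0(\theta)$ with the following properties,
where $c>0$ does not depend on $N$.
\begin{enumerate}[(a)]
\item $|e_0'|\ge c$, and $e_0(\theta)$ is at distance at least $c$ from
$\R\setminus U$ and from $\spec h(y)$ for some $y=y(\theta)$.
\item There is a real unit vector $\varphi$, supported in $[N,8N]$, with
$\|(H-e_0(\theta))\varphi\|\le\exp(-N^\nu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Plane waves cut off to $\sqrt q$ sites show that, for large $q$, the spectrum
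of every $h(x)$ meets the middle third of $U$. Each band has length at most
$2\pi/q$ \cite{DS}, so some band lies in $U$. By Chambers' formula \cite{Ch},
the discriminant of $h(x)$ is $D(E)-2\lambda^q\cos qx$, with a polynomial $D$
independent of $x$.

Exclude the finitely many $x_0$ for which $\sin qx_0=0$, or one of
$2\lambda^q\cos qx_0\pm2$ is a critical value of $D$. For any other $x_0$, and
$x$ near $x_0$, we have an isolated band $[E_-(x),E_+(x)]\subset U$ on which
$D'\ne0$. At fixed quasimomentum its band function has $x$-derivative
$-2q\lambda^q\sin(qx)/D'(E)$, which has one sign on the whole band. We assume
that the sign is positive. Otherwise we use the upper edge, and a maximum in
\eqref{e0} below.

Let $\Pi$ be the spectral projection of $h(x_0)$ for this band. First order
perturbation theory in each Floquet fiber gives
\begin{equation}\label{positive}
\Pi\,\partial_xh(x_0)\,\Pi\ge c\,\Pi .
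\end{equation}
Choose a compact interval $U'\subset U$ which contains the band in its
interior and meets no other band. Let $\delta>0$ be small, depending on $x_0$.

Take $n_0$ and $\xi$ from Lemma \ref{stretch}(b), and put $x=g_{n_0}$. This
differs from $\theta$ by a constant. Suppose that $|x-x_0|\le\delta$. Let
$\xi_n'=\min(\xi_n,\delta)$, extended by $\delta$ to all of $\Z$. The interval
$Z$ where $\xi_n'<\delta$ has length comparable to $\epsilon^{-1/2}$, and
$|\nabla\xi'|\le C\epsilon^{1/2}$. The operator $h_1(x)$ with potential
$2\lambda\cos(\omega n+x+\xi_n')$ agrees with $H$ on $Z$. It is within
$C\delta$ of $h(x_0)$, so the endpoints of $U'$ are not in its spectrum.
Define
\begin{equation}\label{e0}
e_0=\min\big(\spec h_1(x)\cap U'\big).
\end{equation}

A Floquet solution of $h(x)$, cut off to $\epsilon^{-1/4}$ sites around $n_0$,
shows that $e_0\le E_-(x)+o(1)$ as $N\to\infty$. Hence $e_0$ is at distance at
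least $c\delta$ from $\spec h(x+s)$ for $\delta/2\le s\le\delta$. The essential
spectrum of $h_1(x)$ is $\spec h(x+\delta)$, so $e_0$ is an isolated simple
eigenvalue. Its normalized eigenvector $\varphi_1$ satisfies
$\|\varphi_1-\Pi\varphi_1\|\le C\delta$. By \eqref{positive},
\[
e_0'=\langle\varphi_1,\partial_xh_1(x)\varphi_1\rangle\ge c-C\delta\ge c/2.
\]
This proves (a).

Now let $h_2$ be defined like $h_1$, with $\max(\xi_n',\delta/2)$ in place of
$\xi_n'$. These phases vary slowly. Cutting an approximate eigenvector with a
slowly varying partition of unity, we see that $\spec h_2$ lies within $o(1)$
of $\bigcup_{\delta/2\le s\le\delta}\spec h(x+s)$. Thus $e_0$ stays away from
$\spec h_2$, and
\[
\varphi_1=(h_2-e_0)^{-1}(h_2-h_1)\varphi_1 .
\]
By the Combes--Thomas estimate, $\varphi_1$ decays exponentially away from
$\{\xi_n'<\delta/2\}$, at a rate independent of $N$. That set is at distance
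at least $c\epsilon^{-1/2}$ from the complement of $Z$. The normalized
restriction of $\varphi_1$ to $Z$ therefore satisfies (b).

Finally, finitely many of the arcs $|x-x_0|\le\delta$, chosen independently of
$N$, cover $\T$ up to measure $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdense}]
Fix $a>0$, and take $U,q,\eta,N$ as in Lemma \ref{well}. Let $\theta$ lie in
one of the arcs. By \eqref{shnol} and Chebyshev's inequality, there are an
energy $E$ and a real solution $\psi$ with
\[
|E-e_0(\theta)|\le2\exp(-N^\nu),\qquad|\psi_n|\le4(1+|n|),\qquad
\sum_{|n|\le8N}\psi_n^2\ge1.
\]
If $W$ is even, we can first antisymmetrize $\varphi$. Then $\psi$ is odd,
which gives the statement for the half line.

Lemma \ref{stretch}(a) applies to $E$, and by symmetry it applies on the
negative half line too. By Lemma \ref{close}, for every $\ell\ge\ell_0=16N$,
the energy $E$ lies within $\exp(-\ell^{3\beta})$ of a branch of scale $\ell$.
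We show that mobility passes from each scale to the next.

If $E$ is not mobile at scale $\ell_0$, then by Lemma \ref{flat},
$e_0(\theta)$ lies within $C\sigma_{\ell_0}$ of $F_{\ell_0}(a)$. Since
$|e_0'|\ge c$, this confines $\theta$ to a set of measure at most
$\ell_0^C\sigma_{\ell_0}$.

If $E$ is mobile at scale $\ell$ but not at scale $2\ell$, then a branch of
scale $\ell$ with $|\partial_\theta e|>\sigma_\ell$ lies within
$C\sigma_{2\ell}$ of $F_{2\ell}(a)$. By Lemma \ref{flat}, this confines
$\theta$ to a set of measure at most
\[
\ell^C\sigma_{2\ell}/\sigma_\ell=\ell^C\exp\big(-(2^\beta-1)\ell^\beta\big).
\]
The sum of these measures over $\ell\ge\ell_0$ tends to zero as $N\to\infty$,
and $\eta$ is arbitrary. So for almost every $\theta$ there is an energy
$E\in U$ which has a nonzero linearly bounded solution $\psi$, is mobile at all
large scales, and lies outside $\spec h(y)$ for some $y$.

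For almost every $(a,\theta)$, Lemmas \ref{shear} and \ref{decay} now apply to
$E$. Since $1-\kappa>r+1-\rho$, at every large scale $N$ both intervals in
\eqref{poisson} contain an interval $b$ with $u_b\ge cN^{2\nu}$. By
\eqref{detlower} and \eqref{poisson},
\[
|\psi_n|\le N^Ce^{-cN^{2\nu}}\le e^{-|n|^\nu},\qquad 2N\le|n|\le4N.
\]
Thus $E$ is an eigenvalue of the required kind. We finish by letting $U$ range
over the intervals with rational endpoints.
\end{proof}

\noindent\textbf{Remark.}
The last paragraph shows what remains to be done for $\lambda\le1$. Let
$\mathcal O$ be the open set of energies lying outside the spectrum of some
$h(y)$. For almost every $(a,\theta)$, any continuous spectrum in $\mathcal O$
is carried by the energies that lie within $C\sigma_\ell$ of $F_\ell(a)$ for
infinitely many $\ell$. This set has Hausdorff dimension zero and does not
depend on $\theta$. For $\lambda>1$, Lemma \ref{mainlemma} shows that it
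carries no spectral measure. We have no substitute for that lemma when
$\lambda\le1$.

\end{document}
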